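\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hto}{{\rm h_{top}}}
\newcommand{\hvo}{{\rm h_{vol}}}
\newcommand{\hp}{{\rm h_{pol}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Card}{Card}

\begin{document}
\title[Equality in Manning's inequality]{Equality in Manning's inequality\\ for surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the topological entropy of the geodesic flow of a closed surface of genus at least two equals the growth rate of the volume of balls in the universal cover. We first prove that equality forces every non-minimizing geodesic to stay between two homotopic shortest closed geodesics. For generic metrics, equality is therefore equivalent to the absence of conjugate points, which is a converse to a theorem of Freire and Ma\~n\'e. We then study a surface containing a band of revolution, for which equality holds although there are conjugate points.
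\end{abstract}

\section{Introduction and main results}

Let $(M,g)$ be a smooth closed Riemannian manifold and let $\phi$ be its geodesic flow on the unit tangent bundle $SM$. We denote by $X$ the universal cover, endowed with the lifted distance $d$, and by $\Ga$ the group of deck transformations. Geodesics have unit speed. A geodesic of $X$ which minimizes the length between any two of its points is a \emph{line} if it is defined on $\R$, and a \emph{ray} if it is defined on $[0,\infty)$. The metric has no conjugate points if and only if all complete geodesics of $X$ are lines.

\subsection{Topological and volume entropies.}
Let $S_T(\eps)$ be the maximal cardinality of a $(T,\eps)$-separated subset of $SM$, and fix $o\in X$. One sets
\[
\hto=\lim_{\eps\to0}\limsup_{T\to\infty}\frac1T\log S_T(\eps),\qquad
\hvo=\lim_{r\to\infty}\frac1r\log\Vol B(o,r).
\]
Manning \cite{Man} proved that $\hto\geq\hvo$. Labrousse \cite{Lab} carried his argument to the polynomial scale: the degree of growth of $\Vol B(o,r)$ is at most $\hp+1$, where $\hp$ is the polynomial entropy of $\phi$. Her inequality is an equality for flat tori and is strict for generic tori of revolution.

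Freire and Ma\~n\'e \cite{FM} showed that $\hto=\hvo$ when there are no conjugate points. We are interested in the opposite question: which metrics satisfy $\hto=\hvo$?

On the two-torus equality means $\hto=0$. Glasmachers and Knieper \cite{GK} proved that $X$ is then foliated by lines of any prescribed irrational rotation number, with a corresponding statement for rational ones. Bernard and Labrousse \cite{BL} proved that, on the two-torus, equality at the polynomial scale characterizes the flat metrics. Paternain and Petean \cite{PP} asked for strictness in Manning's inequality under a hypothesis on the homology of the loop space, which never holds for surfaces. In genus at least two, the closest result we know is the following, due to Glasmachers, Knieper, Ogouyandjou and Schr\"oder \cite{GKOS}. Let $\mathcal M\subset SM$ be the projection of the set of vectors tangent to lines. Then
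\begin{equation}\label{GKOS}
\hto(\phi_{|\mathcal M})=\hvo .
\end{equation}
The problem is thus to decide when the other geodesics create additional entropy. To our knowledge this was open.

\subsection{The equality case for surfaces.}
From now on, $M$ is a closed orientable surface of genus at least two. (Both entropies are unchanged in a finite cover, so orientability is no restriction.) The cover $X$ has a circle at infinity $\partial X$.

Let $\tau\in\Ga$ be nontrivial and not a proper power. The $\tau$-invariant lifts of the shortest closed geodesics in the free homotopy class of $\tau$ are the \emph{axes} of $\tau$. The closed region $A_\tau$ between the two extreme axes is the \emph{strip} of $\tau$. It reduces to one line when the shortest closed geodesic is unique. The geodesics contained in $A_\tau$ define a compact invariant set $\mathcal T_\tau\subset SM$.

\begin{thm}\label{main}
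The equality $\hto=\hvo$ holds if and only if the following two conditions are satisfied:
\begin{enumerate}
\item every complete geodesic of $X$ which is not a line is contained in the interior of a strip $A_\tau$;
\item $\hto(\phi_{|\mathcal T_\tau})\leq\hvo$ for every $\tau$.
\end{enumerate}
In this case, for every $\xi\in\partial X$, the plane $X$ is foliated by lines ending at $\xi$.
\end{thm}

\begin{cor}\label{generic}
Assume that each nontrivial free homotopy class contains a unique shortest closed geodesic. Then $\hto=\hvo$ if and only if $g$ has no conjugate points.
\end{cor}

This assumption is $C^\infty$-generic. Indeed, bumpy metrics are generic \cite{An}. They have finitely many closed geodesics of bounded length, and these lengths can be perturbed independently.

\begin{cor}\label{contractible}
If $g$ has a contractible closed geodesic, then $\hto>\hvo$.
\end{cor}

The assumption in Corollary \ref{generic} cannot be removed.

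\begin{thm}\label{example}
Every closed orientable surface of genus at least two carries a smooth metric with conjugate points for which $\hto=\hvo$.
\end{thm}

We follow the scheme of \cite{Man} and \cite{Lab}: we shoot geodesics from one point of $X$, count them by means of the volume of balls, and project them to a separated set. Our geodesics, however, are allowed to have \emph{defects}, that is, short windows on which they do not minimize. One defect can be placed at about $T$ positions along a geodesic of length $T$. This is a polynomial gain, which $\hto$ does not see; a gain of the same kind makes the inequality of \cite{Lab} strict for tori of revolution. In higher genus the defects can be repeated, and the resulting factors, of order $T^k/k!$, add up to an exponential gain.

The gluing by constrained minimization is in the tradition of Bolotin and Rabinowitz \cite{BR}. The use of a divergent Poincar\'e series to obtain a strict inequality between exponents comes from Dal'Bo, Otal and Peign\'e \cite{DOP}. Our proofs rely on the order of the circle at infinity, and we do not treat higher dimensions.

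Section 2 collects the facts we need about lines. In Section 3 we show that a configuration called a gate implies $\hto>\hvo$. In Section 4 we describe the metrics without gates and prove Theorem \ref{main} and its corollaries. Section 5 is devoted to Theorem \ref{example}.

\section{Minimal geodesics and the circle at infinity}

\subsection{Morse's theory.}
A hyperbolic metric on $M$ identifies $\ov X=X\cup\partial X$ with the closed disc. The $\Ga$-orbits in $\partial X$ are dense. The stabilizer of a point $\xi\in\partial X$ is trivial or infinite cyclic. We call $\xi$ \emph{regular} in the first case and \emph{periodic} in the second. The periodic points form a countable set.

We use the following results of Morse \cite{Mor}.

\smallskip
\noindent\textbf{(M1)} Minimizing segments, rays and lines stay at uniformly bounded distance from hyperbolic ones. In particular they have ends in $\ov X$, and any two distinct points of $\ov X$ are joined by one of them. Two rays with the same end stay at bounded distance. Consider a sequence of minimizing curves whose ends converge. If the two limits are distinct, a subsequence converges, locally uniformly and in $\ov X$, to a minimizing curve joining them. If the limits are the same point of $\partial X$, the curves shrink to that point.

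\smallskip
\noindent\textbf{(M2)} Let $\xi$ be periodic, and let $\tau$ be the generator of its stabilizer for which $\xi$ is attracting. The axes of $\tau$ are pairwise disjoint lines ending at $\xi$, and there are two extreme ones, possibly equal. Every ray $\rho$ ending at $\xi$ is asymptotic to an axis $\alpha$, that is, $d(\rho(t),\alpha(t+c))\to0$ for some $c\in\R$.
\smallskip

Recall also that two distinct lines meet at most once, and that two distinct rays issued from $x$ meet only at $x$.

\begin{lem}\label{arcs}
For $x\in X$, the map which sends the initial vector of a ray to its end extends to a continuous monotone map of degree one $e:S_xX\to\partial X$. Each fibre $J_x(\xi)=e^{-1}(\xi)$ is a point or a closed arc, whose extremities are initial vectors of rays ending at $\xi$.
\end{lem}

\begin{proof}
The initial vectors of rays form a closed set $R_x$. By (M1), the end map $R_x\to\partial X$ is continuous and onto. It weakly preserves the cyclic order, since distinct rays meet only at $x$. Consider a component of $S_xX\setminus R_x$. The two rays bounding it have the same end, for otherwise a ray going to an intermediate point of $\partial X$ would start in this component. We extend $e$ by this common value.
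\end{proof}

\subsection{Horofunctions.}
A \emph{horofunction at} $\xi\in\partial X$ is a locally uniform limit of functions $d(\cdot,y_j)-d(o,y_j)$ with $y_j\to\xi$. Up to a constant, the Busemann function $b_\rho=\lim_{t\to\infty}(d(\cdot,\rho(t))-t)$ of a ray or a line is a horofunction at its end.

A geodesic $\ga$ is \emph{calibrated} by a $1$-Lipschitz function $b$ if $b(\ga(t))+t$ is constant. A ray or a line is calibrated by its own Busemann function. If $b$ is a horofunction at $\xi$, then from each point $x$ starts a calibrated ray ending at $\xi$, namely a limit of segments $[x,y_j]$.

If $b$ is differentiable at $x$, every calibrated ray from $x$ has initial vector $-\nabla b(x)$. Moreover $b$ is differentiable at each point of a calibrated line, where it is squeezed between two smooth distance functions. Hence:
\begin{equation}\label{nocross}
\text{a calibrated ray which meets a calibrated line is contained in it.}
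\end{equation}

The next statement is due to Schr\"oder \cite{Sch}. We give a short proof by an area argument.

\begin{prop}\label{unique}
At a regular point $\xi$ there is only one horofunction $b_\xi$.
\end{prop}

\begin{proof}
Let $b,b'$ be horofunctions at $\xi$ and set $w=b-b'$. Almost everywhere, $-\nabla b(x)$ and $-\nabla b'(x)$ belong to $J_x(\xi)$, so $|\nabla w(x)|$ is at most the length $|J_x(\xi)|$ of this arc. The points $h^{-1}\xi$, $h\in\Ga$, are distinct, so the arcs $J_x(h^{-1}\xi)$ are disjoint. For almost every $x$ we get
\[
\sum_{h\in\Ga}|\nabla w(hx)|\leq\sum_{h\in\Ga}|J_x(h^{-1}\xi)|\leq2\pi .
\]
Integrating over a fundamental domain gives $\int_X|\nabla w|<\infty$.

Assume that $w(x)<w(y)$. Along a $b$-calibrated ray from $x$ one has $w\leq w(x)$. Along a $b'$-calibrated ray from $y$ one has $w\geq w(y)$. These rays stay at bounded distance. So there are infinitely many disjoint balls of a fixed radius on which $w$ oscillates by at least $w(y)-w(x)$. Since $w$ is $2$-Lipschitz and $\Ga$ is cocompact, the Poincar\'e inequality gives a uniform positive lower bound for $\int|\nabla w|$ on these balls. This is a contradiction. Hence $w=w(o)=0$.
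\end{proof}

Consequently, for regular $\xi$, the function $d(\cdot,y)-d(o,y)$ tends to $b_\xi$ as $y\to\xi$, and $b_\xi$ depends continuously on the regular point $\xi$. Every ray or line ending at $\xi$ is calibrated by $b_\xi$. By \eqref{nocross}, the lines ending at $\xi$ are pairwise disjoint.

\begin{lem}\label{minset}
Let $\xi^-\neq\xi^+$ be regular and set $B=b_{\xi^-}+b_{\xi^+}$. Then $B$ reaches its minimum exactly on the union of the lines joining $\xi^-$ to $\xi^+$.
\end{lem}

\begin{proof}
Let $\ga$ be such a line. Up to a constant, $B$ is the sum of the two Busemann functions of $\ga$. This sum is nonnegative and vanishes on $\ga$.

Conversely, let $B(z)=\min B$, and let $\rho^\pm$ be rays from $z$ to $\xi^\pm$. Then
\[
b_{\xi^+}(\rho^-(s))\geq B(z)-b_{\xi^-}(\rho^-(s))=b_{\xi^+}(z)+s .
\]
Hence $d(\rho^-(s),\rho^+(t))\geq s+t$, and the two rays form a line.
\end{proof}

\begin{lem}\label{periodic}
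Let $\xi$ and $\tau$ be as in (M2).
\begin{enumerate}
\item If two distinct lines ending at $\xi$ meet at $x$, then $x$ is interior to $A_\tau$.
\item Only countably many regular points are joined to $\xi$ by two distinct lines.
\end{enumerate}
\end{lem}

\begin{proof}
Let $l$ be the common period of the axes. The Busemann function of an axis satisfies $b\circ\tau=b-l$, so it calibrates all the axes. By (M2), the same holds for the Busemann function of any line ending at $\xi$. By \eqref{nocross}, such a line is an axis or meets no axis.

The lines ending at $\xi$ which lie in one component of $X\setminus A_\tau$ are all asymptotic to the axis bounding this component. They have the same Busemann function up to a constant, so they are pairwise disjoint. This proves (1).

A line from a regular point $\eta$ to $\xi$ lies in the component of $X\setminus A_\tau$ adjacent to $\eta$. Two such lines bound a nonempty open region. The regions obtained for different points $\eta$ are disjoint, since their boundary lines do not cross. This proves (2).
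\end{proof}

\section{Gates and the growth of the volume of balls}

\begin{Def}
A \emph{gate} consists of two regular points $\xi^-,\xi^+$, a line $\ell$ whose ends separate $\xi^-$ from $\xi^+$ in $\partial X$, and a compact segment $G\subset\ell$, such that $B=b_{\xi^-}+b_{\xi^+}$ satisfies
\[
\min_XB<\min_GB<\min_{\partial G}B .
\]
\end{Def}

The purpose of this section is to prove the following.

\begin{prop}\label{strict}
If there exists a gate, then $\hto>\hvo$.
\end{prop}

We fix a gate and use the following notation.
\begin{itemize}
\item $\lambda=\hvo>0$, and $|h|=d(o,ho)$ for $h\in\Ga$;
\item $R\geq1$ is such that $G\subset B(o,R)$;
\item $x_0$ is a point of $G$.
\end{itemize}

\subsection{Passing through a gate.}

\begin{lem}\label{pass}
There exist $L,\delta>0$ and open neighbourhoods $U^\pm$ of $\xi^\pm$ in $\ov X$, with $U^\pm\cap X$ at distance greater than $4L$ from $G$, such that the following holds. Let $p\in U^-\cap X$ and $q\in U^+\cap X$, and let $x$ minimize $d(p,\cdot)+d(\cdot,q)$ on $G$. Then any two minimizing segments $[p,x]$ and $[x,q]$ form a geodesic $\ga$. If $\ga(0)=x$, one has
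\begin{equation}\label{defect}
d(\ga(-L),\ga(L))\leq2L-\delta .
\end{equation}
\end{lem}

\begin{proof}
Take $U^-$ and $U^+$ on opposite sides of $\ell$. As $(p,q)\to(\xi^-,\xi^+)$, the function $d(p,\cdot)+d(\cdot,q)$ converges to $B$ uniformly on $G$, up to additive constants. So $x\notin\partial G$ when $U^\pm$ are small.

By the first variation formula, the velocities of the two segments at $x$ have the same component along $\ell$. Subsegments of a line are the unique minimizers between their ends. Hence each of our two segments meets $\ell$ only at $x$, and does so transversally. The first arrives from the side of $\xi^-$ and the second leaves towards the side of $\xi^+$. The normal components of the two unit velocities thus have the same sign, and the velocities coincide.

Assume that \eqref{defect} fails for every choice of $L$, $\delta$ and $U^\pm$. We then obtain geodesics $\ga_j$ as above, with $(p_j,q_j)\to(\xi^-,\xi^+)$ and $d(\ga_j(-j),\ga_j(j))\geq2j-1/j$. A subsequence converges to a line from $\xi^-$ to $\xi^+$ which meets $G$. By Lemma \ref{minset}, $\min_GB=\min_XB$, a contradiction. Once $L$ and $\delta$ are found, we shrink $U^\pm$ to obtain the condition on the distance.
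\end{proof}

\subsection{Counting the translates of the gate.}
Set
\[
\mathcal A=\{h\in\Ga\mid hG\subset U^+,\ h^{-1}G\subset U^-\}.
\]

\begin{lem}\label{diverge}
One has $\sum_{h\in\mathcal A}e^{-\lambda|h|}=\infty$.
\end{lem}

\begin{proof}
Let $N(r)=\Card\{h\mid |h|\leq r\}$ and let $D$ be the diameter of $M$. Comparison with the volume of balls shows that $\frac1r\log N(r)\to\lambda$. Cutting a minimizing segment in two gives $N(r+s)\leq N(r+D)N(s+D)$. So $r\mapsto N(r+2D)$ is submultiplicative, and $N(r+2D)\geq e^{\lambda r}$. Therefore
\[
\sum_{h\in\Ga}e^{-\lambda|h|}=\lambda\int_0^\infty N(r)e^{-\lambda r}\,dr=\infty .
\]

Since $\ov X\times\ov X$ is compact and the action on $X$ is proper, there exist $\zeta^\pm\in\partial X$ with the following property: for all neighbourhoods $V^\pm$ of $\zeta^\pm$, the series still diverges when restricted to the elements $h$ with $ho\in V^+$ and $h^{-1}o\in V^-$.

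Choose $k_\pm\in\Ga$ with $k_\pm\zeta^\pm\in U^\pm$, and set $h'=k_+hk_-^{-1}$. The sets $h'G$ and $h'^{-1}G$ lie at bounded distance from $k_+ho$ and $k_-h^{-1}o$ respectively. Hence $h'\in\mathcal A$ for all the above elements $h$, provided $V^\pm$ are small enough. Since $|h'|\leq|h|+|k_+|+|k_-|$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{strict}.}
Set $m=N(2R+L+1)$. By Lemma \ref{diverge}, there is a finite set $F\subset\mathcal A$ such that $\sum_{h\in F}e^{-\lambda(|h|+2R)}>m$. Fix $s>\lambda$ with
\begin{equation}\label{choice}
\sum_{h\in F}e^{-s(|h|+2R)}\geq m .
\end{equation}
Fix also $\eps\in(0,1)$, smaller than $\delta/2$ and than the injectivity radius of $M$. We prove that $\hto\geq s$.

\smallskip
\noindent\emph{The geodesics.} For a word $w=(a_1,\dots,a_k)\in F^k$, set
\[
h_0=1,\qquad h_i=a_1\cdots a_i,\qquad \Theta(w)=\sum_{i=1}^k(|a_i|+2R).
\]
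Let $x_k=h_kx_0$. Choose points $x_i\in h_iG$, $0<i<k$, which minimize $\sum_{i=1}^kd(x_{i-1},x_i)$, and join consecutive points by minimizing segments. For $0<i<k$ one has
\[
h_i^{-1}x_{i-1}\in a_i^{-1}G\subset U^-,\qquad h_i^{-1}x_{i+1}\in a_{i+1}G\subset U^+ .
\]
So Lemma \ref{pass} applies at $h_i^{-1}x_i$, and the segments form a geodesic $\ga_w$, which we extend to $\R$. Write $x_i=\ga_w(t_i)$ with $t_0=0$. Then:
\begin{enumerate}
\item[(a)] $\ga_w$ minimizes on each interval $[t_{i-1},t_i]$;
\item[(b)] $t_i-t_{i-1}>4L$ and $t_k\leq\Theta(w)$;
\item[(c)] $d(\ga_w(t_i-L),\ga_w(t_i+L))\leq2L-\delta$ for $0<i<k$.
\end{enumerate}

\smallskip
\noindent\emph{The defects locate the gates.} Let $w,w'\in F^k$ satisfy $\Theta(w),\Theta(w')\leq T$, and assume that
\begin{equation}\label{close}
d(\ga_w(t),\ga_{w'}(t))\leq\eps\quad\text{for all }t\in[0,T].
\end{equation}
We claim that $|t_i-t_i'|<L$ for $0\leq i<k$. This is clear for $i=0$. Assume it for $i-1$, and suppose for instance that $t_i\leq t_i'$. By (b), $t_i-L>t'_{i-1}$. By (c) and \eqref{close}, $\ga_{w'}$ does not minimize on $[t_i-L,t_i+L]$, because $2\eps<\delta$. By (a), $t_i+L>t_i'$, which proves the claim.

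It follows that $d(h_io,h_i'o)\leq2R+L+1$ for $0<i<k$. Given $w$, there are at most $m$ possibilities for each of these elements $h_i'$, and $\Card F$ possibilities for the last letter of $w'$. So at most $m^{k}\Card F$ words $w'$ satisfy \eqref{close}.

\smallskip
\noindent\emph{The separated set.} Assume that \eqref{close} fails. Both geodesics start from $x_0$, so their distance equals $\eps$ at some time of $[0,T]$. At that time their projections to $M$ are also at distance $\eps$. Hence their initial vectors project to $(T,\eps)$-separated points of $SM$. Selecting words one after another, we get
\[
S_T(\eps)\geq\frac{\Card\{w\in F^k\mid\Theta(w)\leq T\}}{m^k\Card F}.
\]

There is an integer $C$ such that $k\leq\Theta\leq Ck$ on $F^k$. By \eqref{choice}, $\sum_{w\in F^k}e^{-s\Theta(w)}\geq m^k$. So for some integer $T\in[k,Ck]$, at least $m^ke^{s(T-1)}/(Ck)$ words satisfy $T-1<\Theta(w)\leq T$. For this $T$,
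\[
S_T(\eps)\geq\frac{e^{s(T-1)}}{CT\Card F}.
\]
Letting $k\to\infty$ gives $\hto\geq s>\lambda$. \qed

\section{The metrics without gates}

Let $\mathcal D$ be the set of regular points which are not joined to any periodic point by two distinct lines. By Lemma \ref{periodic}, its complement is countable, so $\mathcal D$ is dense in $\partial X$.

\subsection{Foliations by lines.}

\begin{prop}\label{fill}
Assume that there is no gate, and let $\xi\in\mathcal D$. Then every point of $X$ lies on a line having $\xi$ as an end.
\end{prop}

\begin{proof}
We orient these lines away from $\xi$. Assume that $x$ lies on none of them. Let $I_1$ (resp.\ $I_2$) be the set of points $\zeta\in\partial X\setminus\{\xi\}$ for which some line from $\xi$ to $\zeta$ has $x$ on its left (resp.\ right).

These two sets cover the open interval $\partial X\setminus\{\xi\}$, and they are closed in it by (M1). When $\zeta$ tends to $\xi$, the lines shrink to $\xi$. Hence $I_1$ contains the points near one end of the interval and $I_2$ the points near the other. So there exists $\zeta\in I_1\cap I_2$. It is joined to $\xi$ by two distinct lines, and is therefore regular.

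Let $\ell$ be a line whose ends separate $\xi$ from $\zeta$. Each line from $\xi$ to $\zeta$ crosses $\ell$ exactly once, and these lines are pairwise disjoint. Their crossing points form a set $K=K_1\cup K_2$, divided according to the side on which $x$ lies. By (M1), $K_1$ and $K_2$ are compact. As they are disjoint and nonempty, there are four points $y_0,y_1,y_2,y_3$, in this order on $\ell$, with
\[
y_1,y_3\in K,\qquad y_0,y_2\notin K .
\]
Set $G=[y_0,y_2]$ and $B=b_\xi+b_\zeta$. By Lemma \ref{minset},
\[
\min_GB=B(y_1)<\min_{\partial G}B .
\]

Let $\sigma$ be the line from $\xi$ to $\zeta$ through $y_3$. The segment $G$ lies strictly on one side of $\sigma$. Choose a regular point $\zeta'$ close to $\zeta$, on the other side of $\sigma$, and set $B'=b_\xi+b_{\zeta'}$. The ends of $\ell$ still separate $\xi$ from $\zeta'$, and by continuity $\min_GB'<\min_{\partial G}B'$.

The lines from $\xi$ to $\zeta'$ are disjoint from $\sigma$, since $\xi$ is regular. They thus lie on the side of $\zeta'$ and miss $G$. By Lemma \ref{minset}, $\min_XB'<\min_GB'$. So $(\xi,\zeta',\ell,G)$ is a gate, a contradiction.
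\end{proof}

\subsection{Proof of Theorem \ref{main}.}
Assume that $\hto=\hvo$. Condition (2) is obvious. By Proposition \ref{strict} there is no gate, so Proposition \ref{fill} applies.

Let $\zeta\in\mathcal D$ and $x\in X$. There is a line through $x$ ending at $\zeta$, and by \eqref{nocross} it contains every ray from $x$ to $\zeta$. So $J_x(\zeta)$ reduces to one vector $V_\zeta(x)$, which is tangent to a line. Uniqueness and (M1) show that the vector field $V_\zeta$ is continuous.

Now let $\xi$ be any point of $\partial X$. Take $\zeta_j\in\mathcal D$ tending to $\xi$, such that $b_{\zeta_j}$ converges to a horofunction $b$. Passing to the limit, we see that each point lies on a line which ends at $\xi$ and is calibrated by $b$. By \eqref{nocross} this line is unique, so it depends continuously on the point. These lines form the required foliation.

Next, let $\zeta\in\mathcal D$ tend to $\xi$ from one side. By Lemma \ref{arcs}, $V_\zeta(x)$ tends to the corresponding extremity of $J_x(\xi)$. So both extremities of $J_x(\xi)$ are tangent to lines ending at $\xi$.

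Let $\ga$ be a complete geodesic which is not a line. None of its velocity vectors is tangent to a line. Hence, for each $t$, the vector $\dot\ga(t)$ is interior to the arc $J_{\ga(t)}(\xi_t)$, where $\xi_t=e(\dot\ga(t))$. Two distinct lines ending at $\xi_t$ therefore meet at $\ga(t)$, and $\xi_t$ is not regular. By Lemma \ref{periodic}, $\ga(t)$ is interior to the strip associated with $\xi_t$.

It remains to see that $\xi_t$ is constant. Let $\zeta\neq\zeta'$ be in $\mathcal D$. Along $\ga$, the three unit vectors $V_\zeta$, $\dot\ga$ and $V_{\zeta'}$ are continuous and pairwise distinct. Their cyclic order is thus constant, and $\xi_t$ stays in the same component of $\partial X\setminus\{\zeta,\zeta'\}$. Since $\mathcal D$ is dense, $\xi_t$ does not depend on $t$. This proves (1).

Conversely, assume (1) and (2). Then $SM$ is the union of the countably many compact invariant sets $\mathcal M$ and $\mathcal T_\tau$. Each ergodic probability measure is carried by one of them. The variational principle, \eqref{GKOS} and (2) give $\hto=\hvo$. \qed

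\subsection{Proof of the corollaries.}
Under the assumption of Corollary \ref{generic}, all the strips have empty interior. If $\hto=\hvo$, condition (1) says that all complete geodesics are lines, so there are no conjugate points. The converse is the theorem of Freire and Ma\~n\'e \cite{FM}.

For Corollary \ref{contractible}, assume that $\hto=\hvo$ and that $\ga$ is a closed geodesic in $X$. Consider one of the oriented foliations given by Theorem \ref{main}. The curve $\ga$ is nowhere tangent to it, since a geodesic tangent to a leaf is that leaf. So $\ga$ crosses all the leaves in the same direction, say from left to right. The leaf through $\ga(0)$ separates $X$, so $\ga$ cannot return to it. This is a contradiction. \qed

\section{A surface with a band of revolution}

We now prove Theorem \ref{example}. Take a hyperbolic metric on the surface and a simple closed geodesic of length $l$. Near this geodesic the metric reads $dr^2+\cosh^2r\,d\theta^2$, with $\theta\in\R/l\Z$. We cut along the geodesic and insert the band
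\[
\mathcal B=[-1,1]\times\R/l\Z,\qquad g=dr^2+f(r)^2d\theta^2 .
\]
Here $f$ is smooth and even, $f(r)=\cosh(|r|-1)$ near $r=\pm1$, and the only critical point of $f$ in $(-1,1)$ is a nondegenerate maximum at $0$. Thus $f\geq1$.

The resulting metric is smooth and has curvature $-1$ outside $\mathcal B$. Along the closed geodesic $\{r=0\}$ the curvature is a positive constant, so $g$ has conjugate points.

\begin{lem}\label{pole}
A complete geodesic which is not contained in $\mathcal B$ lifts to a line.
\end{lem}

\begin{proof}
In the band, the Clairaut integral $c=f^2\dot\theta$ is constant along geodesics, and $\dot r^2=1-c^2/f^2$. The boundary circles are geodesics, so a geodesic which enters or leaves $\mathcal B$ does so transversally. It then has $|c|<1$ and crosses the whole band in finite time. During such a crossing, the normal component
\[
Y=\sqrt{f^2-c^2}
\]
of the Killing field $\partial_\theta$ is a positive solution of the Jacobi equation. Moreover $Y'=0$ at the entrance and at the exit.

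Consider a geodesic issued from a point $p\notin\mathcal B$, and the solution $J$ of the Jacobi equation with $J(0)=0$ and $J'(0)=1$. We claim that $J>0$ for all $t>0$, and that $J'>0$ whenever the geodesic is outside the interior of $\mathcal B$.

Outside the band one has $J''=J$, which preserves both inequalities. If they hold at the entrance of a crossing, the constant $J'Y-JY'$ is positive. So $J/Y$ increases during the crossing, and $J'>0$ at the exit. This proves the claim.

Hence $p$ has no conjugate point. The exponential map of $X$ at a lift of $p$ is then a covering map, thus a diffeomorphism, and all geodesics issued from this lift are rays. A complete geodesic which is not contained in $\mathcal B$ is outside $\mathcal B$ at arbitrarily negative times. Its lifts are therefore lines.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $\mathcal T\subset SM$ be the compact invariant set formed by the geodesics contained in $\mathcal B$. By Lemma \ref{pole}, $SM=\mathcal M\cup\mathcal T$.

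Gluing the two boundary circles of $\mathcal B$ gives a smooth rotationally symmetric torus, whose geodesic flow contains $\phi_{|\mathcal T}$ as a subsystem. As for the tori of revolution of \cite{Lab}, the critical points of the Clairaut integral on its unit tangent bundle form finitely many circles. Paternain \cite{Pat} proved that a Hamiltonian flow with two degrees of freedom has zero topological entropy on a compact regular energy level if it has a first integral whose critical points on that level form submanifolds. So $\hto(\phi_{|\mathcal T})=0$. By \eqref{GKOS},
\[
\hto=\max\big(\hto(\phi_{|\mathcal M}),\hto(\phi_{|\mathcal T})\big)=\hvo. \qedhere
\]
\end{proof}

\end{document}
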